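\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thm*}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[lem]{Definition}
\newtheorem*{rmk}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\Bl}{B^{\mathrm{lin}}}
\newcommand{\jb}[1]{\langle #1\rangle}

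\title[Multisolitons of 3D Maxwell--Dirac]{Existence of multisoliton solutions of the Maxwell--Dirac system in three dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Maxwell--Dirac system, multisoliton, Coulomb scattering}
\subjclass[2020]{Primary: 35B40. Secondary: 35Q41, 35Q61}

\begin{document}

\begin{abstract}
We construct solutions of the Maxwell--Dirac system that converge as $t\to+\infty$ to a sum of any number of solitary waves, with arbitrary distinct velocities, impact parameters and spin directions. The centers move like interacting point charges, with the logarithmic drift of Coulomb scattering. The construction applies to all nondegenerate solitary waves and assumes neither stability nor coercivity. We prove that the solitary waves of Comech--Stuart \cite{CS} are nondegenerate when their amplitude is small.
\end{abstract}

\maketitle

\section{Introduction}

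\subsection{Background}
Dirac wrote down his equation for the electron in 1928. Coupled to Maxwell's equations, it is the classical field theory underlying quantum electrodynamics, and its localized solutions have long been studied as models of charged particles.

With unit mass and charge, and in the Lorenz gauge, the Maxwell--Dirac system reads
\begin{equation}\label{MD}
 i\partial_t\psi-D\psi-[A]\psi=0,\qquad \Box A=J(\psi),\qquad \partial_\mu A^\mu=0 .
\end{equation}
Here $\psi:\R^{1+3}\to\CC^4$, $A:\R^{1+3}\to\R^4$ and $\Box=\partial_t^2-\Delta$. Indices are lowered with $\operatorname{diag}(1,-1,-1,-1)$. With $\sigma_1,\sigma_2,\sigma_3$ the Pauli matrices,
\begin{gather*}
 \alpha^0=I,\qquad \alpha^l=\begin{pmatrix}0&\sigma_l\\ \sigma_l&0\end{pmatrix},\qquad
 \beta=\begin{pmatrix}I&0\\0&-I\end{pmatrix},\qquad D=-i\alpha^l\partial_l+\beta,\\
 [A]=\alpha^\mu A_\mu,\qquad J^\mu(f,g)=\re (f^*\alpha^\mu g),\qquad J(f)=J(f,f).
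\end{gather*}
We write $(f,g)=\re\int f^*g$ and $\cN=(-\Delta)^{-1}$.

The system is invariant under the Poincar\'e group and under phase rotations. The charge $\int|\psi|^2$ and the energy are conserved. Since the spectrum of $D$ is $(-\infty,-1]\cup[1,\infty)$, the energy is unbounded in both directions and controls no norm.

Local well-posedness goes back to Gross \cite{Gross}, and an almost optimal result is in \cite{DFS}. Solutions with small localized data are global and disperse, with a logarithmic phase correction. We refer to \cite{Georgiev,FST,Psarelli,HIS} for this theory, and to \cite{CL} for the failure of linear scattering.

Not every solution disperses. A \textbf{solitary wave} of frequency $\omega\in(-1,1)$ is a solution $(e^{-i\omega t}\varphi(x),V(x))$, where $\varphi\in H^2\setminus\{0\}$ satisfies
\begin{equation}\label{stat}
 (\omega-D-[V])\varphi=0,\qquad V=\cN J(\varphi).
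\end{equation}
Such waves were found numerically in \cite{Wakano,Lisi}. Their existence was proved variationally by Esteban--Georgiev--S\'er\'e \cite{EGS}; see also \cite{Abenda,Nolasco}. Comech--Stuart \cite{CS} constructed a smooth branch of small waves $\varphi_\omega$ with $\omega$ close to $-1$.

It is then natural to ask whether \eqref{MD} has multisolitons, that is, solutions which split into several solitary waves for large time. To our knowledge, no such solution has been constructed before.

For other equations there are two kinds of results. If the solitons interact exponentially weakly, multisolitons are obtained by solving backward from infinity; see \cite{Merle,Martel,MM}. Unstable and excited states can be included \cite{CLC,CM}, and so can quasilinear problems \cite{MRT}. If the interaction decays like a power, one first builds an approximate solution with a polynomially small error. This was done for the Hartree equation by Krieger--Martel--Rapha\"el \cite{KMR} for two solitons and by Wu \cite{Wu} for any number. See \cite{SW} for the mass-critical Hartree equation and \cite{MMwave,Kadar} for the energy-critical wave equation. The error is then removed using an energy that is coercive up to finitely many directions.

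Neither approach applies to \eqref{MD}. Every solitary wave is charged, so the interaction is of Coulomb type. On the other hand, the linearized energy has infinitely many directions of each sign, and gives no polynomial bound for the linearized flow. We have to handle these two difficulties at once.

\subsection{The point charge problem}\label{sec point}
For $|v|<1$, let $\gamma=(1-|v|^2)^{-1/2}$ and let $\Lambda_v$ be the boost with $\Lambda_v(1,0)=\gamma(1,v)$. Boosting a solitary wave gives the traveling wave
\begin{equation}\label{trav}
 \big(e^{-i\omega t/\gamma}\varphi^v(x-vt),\ V^v(x-vt)\big),
\end{equation}
where, with $y^v=y+\frac{\gamma^2}{\gamma+1}(v\cdot y)v$,
\[
 \varphi^v(y)=\sqrt{\tfrac{\gamma+1}{2}}\Big(I+\tfrac{\gamma}{\gamma+1}\,\alpha\cdot v\Big)e^{i\omega\gamma v\cdot y}\varphi(y^v),
 \qquad V^v(y)=\Lambda_vV(y^v).
\]
Let $\cJ=-iy\times\nabla+\frac12\operatorname{diag}(\sigma,\sigma)$ be the generator of rotations. The \textbf{charge}, \textbf{mass} and \textbf{spin} of $\varphi$ are
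\[
 Q=(\varphi,\varphi),\qquad M=(\varphi,\beta\varphi),\qquad S=(\varphi,\cJ\varphi)\in\R^3.
\]

To see what motion to expect, consider point particles with charges $Q_j$, masses $M_j\ne0$ and distinct final velocities $v_j$. Write $\Lambda_j=\Lambda_{v_j}$ and
\[
 \Lambda_j^{-1}\Lambda_k(1,0)=(\gamma_{jk},n_{jk}),\qquad \gamma_{jk}=\gamma_j\gamma_k(1-v_j\cdot v_k),\qquad |n_{jk}|^2=\gamma_{jk}^2-1 .
\]
Note that $n_{jk}\neq0$ for $j\ne k$. In its rest frame and at proper time $\tau$, the $j$-th particle feels to leading order the electric field $\tau^{-2}E_j$, where
\begin{equation}\label{Ej}
 E_j=-\sum_{k\ne j}\frac{Q_k\,n_{jk}}{4\pi|n_{jk}|^3}.
\end{equation}
By the Lorentz force law it is displaced by $-\frac{Q_j}{M_j}E_j\log\tau$. Since
\[
 \Lambda_j(0,n_{jk})=\gamma_k(1,v_k)-\gamma_{jk}\gamma_j(1,v_j),
\]
this displacement changes $x-v_jt$ by $c_j\log\tau$, with $c_j$ as below. The expected trajectories are therefore
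\begin{equation}\label{Xj}
 X_j(t)=x_j+v_jt+c_j\log t,\qquad
 c_j=\frac{Q_j}{4\pi M_j}\sum_{k\ne j}\frac{Q_k\gamma_k\,(v_k-v_j)}{(\gamma_{jk}^2-1)^{3/2}} .
\end{equation}

\subsection{The main result}
The linearization of \eqref{stat} is the symmetric, real-linear operator
\[
 Lw=(\omega-D-[V])w-2[\cN J(\varphi,w)]\varphi,\qquad w\in H^1(\R^3;\CC^4).
\]
Translations, phase rotations and changes of the spin direction give six elements of its kernel.

\begin{defn}\label{def nd}
A solitary wave $\varphi$ of frequency $\omega$ is \textbf{nondegenerate} if
\begin{enumerate}[label=(\roman*)]
 \item it lies on a $C^\infty$ curve of solitary waves in $H^2$, parametrized by the frequency;
 \item $\dim_{\R}\ker L=6$;
 \item $M\ne0$, $S\ne0$, and $Q':=\mathrm{d}Q/\mathrm{d}\omega\ne0$ at $\omega$.
\end{enumerate}
\end{defn}

Our main theorem says that any such waves can be placed on the trajectories \eqref{Xj}.

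\begin{thm}\label{thm main}
Let $N\ge2$ and $s\ge3$ be integers. Let $\varphi_1,\dots,\varphi_N$ be nondegenerate solitary waves, with frequencies $\omega_j$ and potentials $V_j$. Let $x_1,\dots,x_N\in\R^3$, and let $v_1,\dots,v_N$ be distinct with $|v_j|<1$.

Then there exist $T>0$, $d_1,\dots,d_N\in\R$ and a classical solution $(\psi,A)$ of \eqref{MD} on $[T,\infty)\times\R^3$ such that, with
\[
 \psi_j^\infty=e^{-i(\omega_jt/\gamma_j+d_j\log t)}\varphi_j^{v_j}(x-X_j(t)),\qquad A_j^\infty=V_j^{v_j}(x-X_j(t)),
\]
we have
\begin{equation}\label{limit}
 \lim_{t\to+\infty}\Big(\Big\|\psi-\sum_{j}\psi_j^\infty\Big\|_{H^s}+\Big\|A-\sum_{j}A_j^\infty\Big\|_{L^\infty}
 +\Big\|\nabla_{t,x}\Big(A-\sum_{j}A_j^\infty\Big)\Big\|_{H^s}\Big)=0 .
\end{equation}
\end{thm}

\begin{rmk}\

1. Nondegeneracy concerns only the stationary equation. The waves may be linearly unstable, even with infinitely many unstable eigenvalues. The relative velocities need not be large or small.

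2. By \eqref{limit}, the solution has finite energy and carries no outgoing radiation in either field.

3. The formula for $c_j$ is derived from \eqref{MD} in the proof. In particular $M$ is the inertial mass of the wave, with the inertia of its own field included. For a single Klein--Gordon--Maxwell soliton in an external field, the Lorentz law was justified on finite time intervals by Long--Stuart \cite{LS}.

4. We do not treat equal velocities, uniqueness, or the behavior for $t<T$. We also do not know whether the variational waves of \cite{EGS} are nondegenerate.
\end{rmk}

In Section \ref{sec small} we check Definition \ref{def nd} for the waves of \cite{CS}. This gives an unconditional statement.

\begin{cor}\label{cor small}
There is $\omega_0>-1$ with the following property. Let $N\ge2$ and $\omega_1,\dots,\omega_N\in(-1,\omega_0)$, and let $\varphi_j$ be obtained from the Comech--Stuart wave $\varphi_{\omega_j}$ by any rotation and any constant phase. Then the conclusion of Theorem \ref{thm main} holds for all $s\geq3$, all $x_j$ and all distinct $v_j$ with $|v_j|<1$.
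\end{cor}

\begin{rmk}
Since $N$ is arbitrary, the total charge of these solutions can be any positive number. The small waves have $M<0$, so by \eqref{Xj} they attract each other although their charges have the same sign.
\end{rmk}

Let us describe the proof. As in \cite{KMR,Wu}, we correct modulated solitary waves, and solvability conditions determine the motion of the parameters. The new point is that the error can be made \emph{exponentially} small in time, although the interaction decays like a power. To do so we continue the equations, with their Li\'enard--Wiechert potentials, to complex time, and make a number of corrections proportional to $t$. Iterating on shrinking complex domains is the device by which Neishtadt \cite{Neishtadt} obtained exponential accuracy in averaging theory; see also \cite{Nenciu}. This step inverts only the stationary operator $L$.

Once the error is $O(e^{-\delta t})$ for some $\delta>0$, no energy estimate is needed. By analytic Fredholm theory, the linearization at one wave is invertible with the weight $e^{\nu t}$ for all but countably many $\nu>0$. We take $\nu<\delta$ and patch these inverses together.

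Section \ref{sec approx} contains the approximate solutions. Section \ref{sec reduction} reduces Theorem \ref{thm main} to a linear estimate, which is proved in Section \ref{sec linear}. Section \ref{sec small} proves Corollary \ref{cor small}.

\section{Approximate solutions}\label{sec approx}

Set $m=s+5$, $\jb y=(1+|y|^2)^{1/2}$ and $\|f\|_{H^n_\kappa}=\|e^{\kappa\jb y}f\|_{H^n}$. Fix a smooth $\zeta:[0,\infty)\to[0,1]$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. The symbol $c'$ denotes a positive constant that may decrease from line to line.

\subsection{The stationary linearization}
We start with the decay of solitary waves.

\begin{lem}\label{lem decay}
Let $P_0:H^1\to L^2$ be an invertible first order operator with constant matrix coefficients. There is $\kappa_0>0$ such that, if $U$ is a bounded matrix potential with $|U|\le\kappa_0$ outside a ball, then
\[
 \|f\|_{H^1_{\kappa_0}}\le C\big(\|(P_0+U)f\|_{H^0_{\kappa_0}}+\|f\|_{L^2}\big),\qquad f\in H^1 .
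\]
The constant depends only on $P_0$, $\|U\|_{L^\infty}$ and the ball.
\end{lem}

\begin{proof}
Apply $\|g\|_{H^1}\le C\|P_0g\|_{L^2}$ to $g=e^{\min(\kappa_0\jb y,n)}f$. The derivative of the weight, and the part of $U$ outside the ball, contribute at most $C\kappa_0\|g\|_{L^2}$. Absorb this term and let $n\to\infty$.
\end{proof}

Let $\varphi$ satisfy (i) of Definition \ref{def nd}, with $M\neq0$ and $S\ne0$. We apply the lemma, with $P_0=\omega-D$, to \eqref{stat} and to its derivatives in $y$ and in the frequency. By elliptic regularity and induction, the curve $\varphi_{\omega'}$ and all its derivatives are bounded in every $H^n_{\kappa_0}$ for $\omega'$ near $\omega$.

Choose orthonormal vectors $e_1,e_2\perp S$ and put $\cJ_a=e_a\cdot\cJ$. For small $p=(p_v,p_\omega,p_\eta)\in\R^3\times\R\times\R^2$, let
\[
 \varphi[p]=\big(e^{-i(p_{\eta,1}\cJ_1+p_{\eta,2}\cJ_2)}\varphi_{\omega+p_\omega}\big)^{p_v},\qquad
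 \Omega(p)=(\omega+p_\omega)\sqrt{1-p_v\cdot p_v}.
\]
These are the profile and the frequency of a traveling wave \eqref{trav}. Fix $\kappa>0$ so small that $p\mapsto\varphi[p]$ is smooth into $H^m_{2\kappa}$, and that $\omega-D:H^m_{\kappa'}\to H^{m-1}_{\kappa'}$ is invertible for $0\le\kappa'\le\kappa$. We use the same $\kappa$ for all the waves $\varphi_j$. Let $\Pi(p)$ be the Taylor polynomial of degree $2$ of $\varphi[p]$ at $p=0$.

For $q\in\R^6$, let $\varphi'q$ be the derivative of $\varphi[p]$ at $0$ in the direction $q$, and define
\begin{equation}\label{Z}
\begin{gathered}
 \cV(q)(y)=\frac1{2\pi}\int J(\varphi,\varphi'q)+\frac1{8\pi}\int\frac{q_v\cdot h}{|h|}\,J(\varphi)(y+h)\dd h,\\
 Z(q)=i\varphi'q-[\cV(q)]\varphi .
\end{gathered}
\end{equation}
We shall see that $Z(q)$ is the error made when the parameters vary at the rate $q$. Let $\cK\subset\ker L$ be the span of $\partial_1\varphi,\partial_2\varphi,\partial_3\varphi,i\varphi,i\cJ_1\varphi,i\cJ_2\varphi$. Let $H^\perp$ be the set of $w\in H^m_\kappa$ that are orthogonal to $\cK$ for $(\cdot,\cdot)$.

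\begin{lem}\label{lem M}
We have $\dim\cK=6$ and
\begin{equation}\label{pair}
 (Z(q),i\varphi)=\tfrac12Q'q_\omega,\qquad (Z(q),\nabla\varphi)=\tfrac12Mq_v .
\end{equation}
If $\varphi$ is nondegenerate, then $\cM(w,q)=Lw+Z(q)$ is an isomorphism from $H^\perp\times\R^6$ onto $H^{m-1}_\kappa$. The same holds with $\kappa/2$ in place of $\kappa$.
\end{lem}

\begin{proof}
Write $J=J(\varphi)$. Its spatial part is divergence free, so $\int J=(Q,0)$. This holds for every solitary wave, and hence $\int J(\varphi,f)=0$ for $f\in\cK$. Since $([B]\varphi,f)=\int B_\mu J^\mu(\varphi,f)$, the constant term of $\cV(q)$ does not contribute to $(Z(q),f)$ for $f\in\cK$.

The derivative of $\varphi[p]$ in the $l$-th component of $p_v$ is $\frac12\alpha^l\varphi+i\omega y^l\varphi$, which is orthogonal to $\varphi$. As $J(\varphi,i\varphi)=0$, we get $(Z(q),i\varphi)=(\varphi'q,\varphi)=\frac12Q'q_\omega$.

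Pairing \eqref{stat} with $\alpha^k\varphi$ gives
\[
 (\varphi,-i\partial_k\varphi)=\omega\int J^k-\int (V^0J^k-V^kJ^0)=0 .
\]
This too holds for every solitary wave. Differentiating it shows that $(Z(q),\partial_k\varphi)=0$ when $q_v=0$.

Now let $q$ be the $l$-th unit vector in the velocity variables. Put
\[
 T_{lk}=(\alpha^l\varphi,-i\partial_k\varphi),\qquad
 I_{lk}=\iint\frac{h^lh^k}{4\pi|h|^3}J_\mu(y+h)J^\mu(y)\dd h\dd y,\qquad I_0=\sum_l I_{ll}.
\]
The two terms of $Z(q)$ give, after an integration by parts,
\[
 (Z(q),\partial_k\varphi)=\tfrac12T_{lk}+\tfrac12\omega Q\delta_{lk}-\tfrac14(I_0\delta_{lk}-I_{lk}).
\]
Pairing \eqref{stat} with $(y^l\partial_k+\frac12\delta_{lk})\varphi$ gives $T_{lk}=-\frac12I_{lk}$. Pairing it with $\varphi$ gives $\omega Q=\sum_lT_{ll}+M+I_0=M+\frac12I_0$. So the right side equals $\frac12M\delta_{lk}$, and \eqref{pair} is proved.

If $q$ is the $a$-th unit vector in the variables $p_\eta$, then $(Z(q),i\cJ_b\varphi)=(\cJ_a\varphi,i\cJ_b\varphi)$. By the commutation relations of $\cJ$, this $2\times2$ matrix is antisymmetric, with off-diagonal entries $\pm\frac12|S|$.

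The pairing between $(q_v,q_\eta)$ and the five functions $\partial_k\varphi$, $i\cJ_b\varphi$ is thus block triangular and invertible, while $i\varphi$ pairs to zero with these $q$. Hence $\dim\cK=6$. If also $Q'\ne0$, then the pairing between $\R^6$ and $\cK$ is invertible.

Finally, $L:H^m_\kappa\to H^{m-1}_\kappa$ is a compact perturbation of $\omega-D$, so it has index $0$. If $\varphi$ is nondegenerate, its kernel is $\cK$. By symmetry its range is then the orthogonal complement of $\cK$. It follows that $\cM$ is an isomorphism.
\end{proof}

\subsection{Definition of approximate solutions}
We solve the wave equation by the advanced potential
\[
 Gf(t,x)=\int\frac{f(t+|h|,x+h)}{4\pi|h|}\dd h .
\]
It commutes with translations and boosts. Suppose that $f(\tau,\xi)=\tilde f(\tau,\xi-z(\tau))$, where $|\dot z|\le\frac12$. A change of variables gives the Li\'enard--Wiechert formula
\begin{equation}\label{LW}
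 Gf(\tau,\xi)=\int\frac{\tilde f(\tau',y')\dd y'}{4\pi\big(\tau'-\tau-Y\cdot\dot z(\tau')\big)},\qquad Y=z(\tau')+y'-\xi,
\end{equation}
where $\tau'\ge\tau$ is determined by $(\tau'-\tau)^2=Y\cdot Y$. Both $\tau'-\tau$ and the denominator are comparable to $|y'-y|$, where $y=\xi-z(\tau)$.

By \emph{frame $j$} we mean the coordinates $(\tau,\xi)$ defined by
\[
 (t,x)=b_j+\Lambda_j(\tau,\xi),\qquad b_j=(0,\,x_j+c_j\log\gamma_j).
\]
We describe the $j$-th wave in this frame and usually omit the index $j$. Its spinor is sought in the form
\[
 e^{-i\Theta(\tau,\xi)}u(\tau,y),\qquad y=\xi-z(\tau),\qquad u=\Pi(p)+w,\qquad \dot z=p_v,\qquad \dot p=q.
\]
Let $\cA$ be the advanced potential of its own current, and $B$ the sum of those of the other waves. As in \cite{LS}, we use the phase to remove $B$ along the world line:
\begin{equation}\label{phase}
 \Theta=\theta(\tau)+y^lB_l(\tau,z),\qquad \dot\theta=\Omega(p)+B_0(\tau,z)+\dot z^lB_l(\tau,z).
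\end{equation}
The Dirac operator with potential $\cA+B$ then maps $e^{-i\Theta}u$ to $e^{-i\Theta}F$, where
\begin{gather}
 F=i\partial_\tau u+\big(\Omega(p)-ip_v\cdot\nabla-D-[\cA]-[\tilde B]\big)u,\label{F}\\
 \tilde B_\mu(\tau,y)=B_\mu(\tau,z+y)-B_\mu(\tau,z)-\delta_\mu^0\,y^l\big(\partial_\tau B_l+p_v\cdot\nabla B_l\big)(\tau,z).\label{Btilde}
\end{gather}

\medskip\noindent\textbf{The leading term.}
Let $B^\circ$ be the sum over $k\ne j$ of the Coulomb potentials of point charges $Q_k$ that move on the lines $\R(\gamma_{jk},n_{jk})$. It is analytic near $(1,0)$ and homogeneous of degree $-1$. Its electric field at $(1,0)$ is $E_j$, given by \eqref{Ej}. The leading term of \eqref{Btilde} will be $\tau^{-2}\Bl(y)$, where
\[
 \Bl_0=-y\cdot E_j,\qquad \Bl_l=y\cdot\nabla B^\circ_l(1,0).
\]
Define $(w^\circ,q^\circ)=\cM^{-1}([\Bl]\varphi)$. We have $([\Bl]\varphi,i\varphi)=0$ and $([\Bl]\varphi,\nabla\varphi)=\frac12QE_j$. So \eqref{pair} yields the Lorentz law
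\begin{equation}\label{Lorentz}
 q_v^\circ=\frac{Q_j}{M_j}E_j,\qquad q^\circ_\omega=0 .
\end{equation}

\medskip\noindent\textbf{Complex time.}
We identify $\CC^4$ with $\R^8$, so that $i$ is a real matrix and $J$ is a real bilinear map, and then complexify. Dot products are extended bilinearly. For large $r$, let
\[
 \Sigma_r=\{\tau\in\CC:\ \re\tau>(r|\tau|)^{1/2}\}.
\]
On $\Sigma_r$ we have $|\tau|>r$, and therefore $(r|\tau+\rho|)^{1/2}\le(r|\tau|)^{1/2}+\frac12|\rho|$ for all $\rho\in\CC$. This implies three properties.
\begin{enumerate}[label=(\alph*)]
 \item If $\tau\in\Sigma_r$ and $|\arg\rho|\le\frac\pi4$, then $\tau+\rho\in\Sigma_r$ and $|\tau+\rho|\gtrsim|\tau|+|\rho|$.
 \item If $\tau\in\Sigma_{r+K}$, then $\Sigma_r$ contains the disc of radius $K/4$ about $\tau$.
 \item If $\tau\in\Sigma_r$ and $\lambda>1$, then $\Sigma_r$ contains the disc of radius $\frac12(\lambda-\sqrt\lambda)(r|\tau|)^{1/2}$ about $\lambda\tau$.
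\end{enumerate}

The unknown is a family $W=(\tilde w_j,\tilde q_j)_{1\le j\le N}$ of holomorphic maps from $\Sigma_r$ to the complexified spaces $H_j^\perp\times\R^6$. Its norm is
\[
 \|W\|_r=\max_j\sup_{\tau\in\Sigma_r}|\tau|^{9/4}\big(\|\tilde w_j(\tau)\|_{H^m_\kappa}+|\tilde q_j(\tau)|\big).
\]
We write $\|W\|_r'$ for the same norm with $\kappa/2$ in place of $\kappa$. Integrating along horizontal rays, we set
\begin{equation}\label{param}
\begin{gathered}
 w=\tau^{-2}w^\circ+\tilde w,\qquad q=\tau^{-2}q^\circ+\tilde q,\qquad p=-\int_\tau^\infty q,\\
 z=-q_v^\circ\log\tau+\int_\tau^\infty\!\!\int_{\tau'}^\infty\tilde q_v .
\end{gathered}
\end{equation}
If $\|W\|_r\le2$, then on $\Sigma_r$
\begin{equation}\label{size}
 \|w\|_{H^m_\kappa}+|q|\lesssim|\tau|^{-2},\qquad |p|+\|u-\varphi\|_{H^m_\kappa}\lesssim|\tau|^{-1},\qquad |z+q_v^\circ\log\tau|\lesssim|\tau|^{-1/4}.
\end{equation}

Let $R$ be large, $r\ge R$, $\|W\|_r\le2$ and $\tau\in\Sigma_r$. We now continue the two potentials to such $\tau$.

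\medskip\noindent\textbf{The potential of the wave itself.}
For $h\in\R^3\setminus\{0\}$, consider the equation
\[
 \rho=\sqrt{Y\cdot Y},\qquad Y=h+z(\tau+\rho)-z(\tau).
\]
By (a) and \eqref{size}, its right side is a contraction of the disc $|\rho-|h||\le|h|/10$. The fixed point is holomorphic in $\tau$, and $\rho=|h|(1+O(|\tau|^{-1}))$. Following \eqref{LW}, we define
\begin{equation}\label{self}
\begin{gathered}
 \cA(\tau,y)=\int J(u(\tau+\rho))(y+h)\,\Gamma(\tau,h)\dd h,\\
 \Gamma=\frac1{4\pi(\rho-Y\cdot\dot z(\tau+\rho))}=\frac{1+O(|\tau|^{-1})}{4\pi|h|}.
\end{gathered}
\end{equation}

\medskip\noindent\textbf{The potential of the other waves.}
Put $\ell=(R|\tau|)^{1/2}$, so that $R\le\ell\le|\tau|$. Let $c>0$ be a small constant depending only on the velocities, and let
\[
 \mathcal P(\tau)=\{(\hat\tau,\xi)\in\CC^4:\ |\hat\tau-\tau|+|\xi|<10c\ell\}.
\]
Let $k\ne j$. For large $R$, a point of $\mathcal P(\tau)$ has coordinates $(\tau^*,\xi^*)=\tau(\gamma_{jk},n_{kj})+O(c\ell)$ in frame $k$.

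To avoid complex singularities, we move the far tail of the $k$-th current to its center. That is, we put $\hat y=y'$ if $|y'|\le cR$ and $\hat y=0$ otherwise, and we solve
\begin{equation}\label{cone}
 (\tau'-\tau^*)^2=Y\cdot Y,\qquad Y=z_k(\tau')+\hat y-\xi^* .
\end{equation}
Let $\lambda=\gamma_{jk}+|n_{kj}|>1$ and write $\tau'=\lambda\tau+\rho$. Fix $c_1>0$ smaller than both $|n_{kj}|$ and $\frac12(\lambda-\sqrt\lambda)$. If $|\rho|\le c_1\ell$, then $\tau'\in\Sigma_r$ by (c), and \eqref{cone} reads
\[
 2|n_{kj}|\tau\rho+\rho^2+O(c\ell|\tau|)=0.
\]
For $c\ll c_1$, Rouch\'e's theorem gives exactly one root in this disc, and it satisfies $\rho=O(c\ell)$. With this root we define a holomorphic function on $\mathcal P(\tau)$ by
\begin{equation}\label{ext}
 B^R=\sum_{k\ne j}\Lambda_j^{-1}\Lambda_k\int\frac{J(u_k(\tau'))(y')\dd y'}{4\pi\big(\tau'-\tau^*-Y\cdot\dot z_k(\tau')\big)} .
\end{equation}
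The denominators are comparable to $|\tau|$. For real data, $\tau'$ is the advanced time in \eqref{LW}, and $\tau'\ge\tau$. For $|y|\le2cR$ we define $\tilde B^R$ from $B^R$ by \eqref{Btilde}.

\medskip
With $\zeta_R=\zeta(|y|/cR)$, the truncated version of \eqref{F} is
\begin{equation}\label{FR}
\begin{aligned}
 F^R(W)={}&i\partial_\tau u+\big(\Omega(p)-ip_v\cdot\nabla-D-[\cA]\big)u\\
 &-\tau^{-2}[\Bl]\varphi-\zeta_R\big([\tilde B^R]u-\tau^{-2}[\Bl]\varphi\big).
\end{aligned}
\end{equation}
There is one such expression for each $j$. Set
\[
 \cT_RW=W-\cM^{-1}F^R(W).
\]
This map preserves the property of being real for real $\tau$. It loses a time derivative, but it contracts if the domain is allowed to shrink by a fixed amount.

\begin{prop}\label{prop T}
There exist $K$ and $R_0$ such that the following hold for $r\ge R\ge R_0$.
\begin{enumerate}[label=(\arabic*)]
 \item If $\|W\|_r\le2$, then $\|\cT_RW\|_{r+K}\le\frac12$.
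 \item If $\|W_1\|_r,\|W_2\|_r\le1$, then $\|\cT_RW_1-\cT_RW_2\|_{r+K}\le\frac12\|W_1-W_2\|_r$.
 \item If $r\ge2R$ and $\|W\|_r\le1$, then $\|\cT_RW-\cT_{2R}W\|'_{r+K}\lesssim e^{-c'R}$.
\end{enumerate}
Statements (1) and (2) also hold for the norms $\|\cdot\|'$.
\end{prop}

\begin{proof}
Let $\|W\|_r\le2$, $K\geq1$ and $\tau\in\Sigma_{r+K}$. Put
\[
 \epsilon=(K^{-1}+R^{-1/2})|\tau|^{-9/4}.
\]
Implicit constants in this proof do not depend on $K$, $R$, $r$, $\tau$ or $W$. We have $|\tau|^{-3}\log|\tau|\lesssim\epsilon$. By (b) and Cauchy's estimate,
\begin{equation}\label{Cauchy}
 \|\dot w\|_{H^m_\kappa}+|\dot q|\lesssim\epsilon .
\end{equation}
By (a), this bound holds on the whole segment from $\tau$ to $\tau+\rho$ in \eqref{self}. We will show that
\begin{equation}\label{claim}
 \|F^R(W)-L\tilde w-Z(\tilde q)\|_{H^{m-1}_\kappa}\lesssim\epsilon .
\end{equation}

For a potential $f$, we write $f=O(g(y))$ if its $H^m$ norm on the unit ball about $y$ is $\lesssim g(y)$ for all $y$. A potential that is $O(1)$ is a bounded multiplier on $H^m_\kappa$. One that is $O(\jb y^2)$ maps $H^m_{2\kappa}$ to $H^m_\kappa$.

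\emph{Step 1: the frozen equation.} Write $v=p_v(\tau)$. For uniform motion at velocity $v$, the kernel in \eqref{self} is
\[
 \Gamma_v(h)=\frac1{4\pi}\big((1-v\cdot v)|h|^2+(v\cdot h)^2\big)^{-1/2}.
\]
Let $\cA_0=\int J(u(\tau))(y+h)\Gamma_v(h)\dd h$ and
\[
 \mathcal E(p,u)=\big(\Omega(p)-iv\cdot\nabla-D-[\cA_0]\big)u.
\]
The map $\mathcal E$ is holomorphic from a neighborhood of $(0,\varphi)$ in $\CC^6\times H^m_\kappa$ to $H^{m-1}_\kappa$, and $\partial_u\mathcal E(0,\varphi)=L$. For real $p$ we have $\mathcal E(p,\varphi[p])=0$. Hence $\mathcal E(p,\Pi(p))=O(|p|^3)$ for real $p$, and so also for complex $p$. By \eqref{size} and \eqref{Cauchy}, in $H^{m-1}_\kappa$,
\begin{equation}\label{step1}
 i\partial_\tau u+\mathcal E(p,u)=i\varphi'q+Lw+O(\epsilon).
\end{equation}

\emph{Step 2: the potential $\cA$.} Let $\bar v=\rho^{-1}(z(\tau+\rho)-z(\tau))$. Then $Y=h+\rho\bar v$, and the equation for $\rho$ gives $\rho-Y\cdot\bar v=(4\pi\Gamma_{\bar v})^{-1}$. Taylor's formula and \eqref{Cauchy} give
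\[
 |\bar v-v|\lesssim|h||\tau|^{-2},\qquad \dot z(\tau+\rho)-\bar v=\tfrac12|h|q_v+O(\epsilon\jb h^2).
\]
Since $\Gamma_v$ is even in $v$, the difference of $\Gamma_{\bar v}^{-1}$ and $\Gamma_v^{-1}$ is $O(|h|^2|\tau|^{-3})$. Therefore
\[
 (4\pi\Gamma)^{-1}=(4\pi\Gamma_v)^{-1}-\tfrac12|h|\,h\cdot q_v+O(\epsilon|h|\jb h^2),
\]
and so
\[
 \Gamma-\Gamma_v=\frac{h\cdot q_v}{8\pi|h|}+O\Big(\frac{\epsilon\jb h^2}{|h|}\Big).
\]
In the same way $u(\tau+\rho)-u(\tau)=|h|\varphi'q+O(\epsilon\jb h^2)$ in $H^m_\kappa$. Thus
\[
 J(u(\tau+\rho))-J(u(\tau))=2|h|J(\varphi,\varphi'q)+O(\epsilon\jb h^2)\quad\text{in }H^m_{2\kappa}.
\]
We insert these expansions into \eqref{self}. Using Minkowski's inequality and
\[
 \int e^{-2\kappa|y+h|}\jb h^2|h|^{-1}\dd h\lesssim\jb y,
\]
we find $\cA-\cA_0=\cV(q)+O(\epsilon\jb y)$.

We also have the cruder bound $\cA-\cA_0=O(|\tau|^{-1})$, since both potentials are $V+O(|\tau|^{-1})$. We use the first bound on $\Pi(p)\in H^m_{2\kappa}$ and the second on $w$. This gives, in $H^m_\kappa$,
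\begin{equation}\label{step2}
 [\cA-\cA_0]u=[\cV(q)]\varphi+O(\epsilon).
\end{equation}

\emph{Step 3: the potential $B^R$.} If we replace $b_j,b_k,z_k,\hat y$ by $0$ and $u_k$ by $\varphi_k$, then \eqref{ext} becomes $B^\circ$, because $\int J(\varphi_k)=(Q_k,0)$. By \eqref{size}, this replacement changes $\tau'$ and the denominator by $O(|y'|+\log|\tau|)$. It changes the numerator by $O(|\tau|^{-1}e^{-2\kappa|y'|})$. So the integrand changes by
\begin{equation}\label{integrand}
 O\big(|\tau|^{-2}(|y'|+\log|\tau|)\,e^{-2\kappa|y'|}\big),
\end{equation}
and hence
\begin{equation}\label{BB}
 |B^R-B^\circ|\lesssim|\tau|^{-2}\log|\tau|\quad\text{on }\mathcal P(\tau).
\end{equation}

The points $(\tau,z+y)$ with $|y|\le2cR$ lie at distance $\gtrsim\ell$ from the boundary of $\mathcal P(\tau)$. At these points, Cauchy's estimate bounds each derivative of positive order of $B^R-B^\circ$ by $C\ell^{-1}|\tau|^{-2}\log|\tau|\lesssim\epsilon$. We expand $B^\circ$ about $(\tau,0)$ and use its homogeneity. On $|y|\le2cR$ we obtain
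\[
 \tilde B^R=\tau^{-2}\Bl+O(\epsilon\jb y^2),\qquad \tilde B^R=O(|\tau|^{-1}).
\]
Again we use the first bound on $\Pi(p)$ and the second on $w$:
\begin{equation}\label{step3}
 \big\|\zeta_R\big([\tilde B^R]u-\tau^{-2}[\Bl]\varphi\big)\big\|_{H^m_\kappa}\lesssim\epsilon .
\end{equation}

\emph{Step 4: conclusion.} By \eqref{step1}, \eqref{step2} and \eqref{step3},
\[
 F^R(W)=Lw+Z(q)-\tau^{-2}[\Bl]\varphi+O(\epsilon).
\]
By the definition of $(w^\circ,q^\circ)$, this is \eqref{claim}. So $\|\cT_RW\|_{r+K}\le C(K^{-1}+R^{-1/2})$, which gives (1) for large $K$ and $R_0$.

For fixed $\tau$, the value $(\cT_RW)(\tau)$ is holomorphic in $W$ along complex lines, because the roots used in \eqref{self} and \eqref{ext} are simple. We apply Cauchy's estimate and (1) on discs of norm radius $1$ centered on the segment from $W_1$ to $W_2$. This gives (2). The whole argument applies with $\kappa/2$ as well.

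For (3), we write
\[
 F^{2R}(W)-F^R(W)=(\zeta_R-\zeta_{2R})\big([\tilde B^{2R}]u-\tau^{-2}[\Bl]\varphi\big)+\zeta_R[\tilde B^R-\tilde B^{2R}]u .
\]
The first term is $O(\epsilon)$ in $H^m_\kappa$ by \eqref{step3}, and it vanishes for $|y|\le cR$. So it is $O(e^{-c'R}\epsilon)$ in $H^m_{\kappa/2}$.

The integrands of $B^R$ and $B^{2R}$ agree for $|y'|\le cR$. By \eqref{integrand}, $|B^R-B^{2R}|\lesssim e^{-c'R}|\tau|^{-2}\log|\tau|$ on $\mathcal P(\tau)$. Cauchy's estimate then gives $\tilde B^R-\tilde B^{2R}=O(e^{-c'R}\epsilon\jb y)$ on $|y|\le 2cR$. So the second term is also $O(e^{-c'R}\epsilon)$ in $H^m_{\kappa/2}$.
\end{proof}

From now on $K$ is fixed. Define
\[
 W^R=\cT_R^{\,n}(0),\qquad n=\lfloor R/K\rfloor-1 .
\]

\begin{lem}\label{lem WR}
For large $R$, we have $\|W^R\|_{2R}\le\frac12$ and
\[
 \sup_{\Sigma_{2R}}\|F^R(W^R)\|_{H^{m-1}_\kappa}\lesssim e^{-c'R},\qquad \|W^R-W^{2R}\|'_{5R}\lesssim e^{-c'R}.
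\]
\end{lem}

\begin{proof}
Parts (1) and (2) of Proposition \ref{prop T} give $\|W^R\|_{2R}\le\frac12$ and
\[
 \|\cT_RW^R-W^R\|_{2R}\le2^{-n-1}.
\]
This proves the first two claims.

Let $\Delta(r)=\|W^R-W^{2R}\|'_r$ for $r\ge4R$, so that $\Delta(4R)\lesssim1$. Up to errors $O(e^{-c'R})$, we may replace $W^R$ by $\cT_RW^R$ and $W^{2R}$ by $\cT_{2R}W^{2R}$. By (3), we may then replace the latter by $\cT_RW^{2R}$. Now (2), for the norms $\|\cdot\|'$, gives
\[
 \Delta(r+K)\le\tfrac12\Delta(r)+Ce^{-c'R}.
\]
We apply this $\lfloor R/K\rfloor$ times.
\end{proof}

We patch these functions together on the real axis. Choose $0\le\varpi\in C_c^\infty((10,40))$ with $\sum_{R\in2^{\mathbb Z}}\varpi(\tau/R)=1$ for $\tau>0$. For $\tau\ge T_0$, with $T_0$ large, let
\[
 W(\tau)=\sum_{R\in2^{\mathbb Z}}\varpi(\tau/R)\,W^R(\tau).
\]
From here on $u,p,z$ are defined from this $W$ by \eqref{param}, and $u^R,p^R,z^R$ from $W^R$. We extend $z$ smoothly to $\R$ with $|\dot z|\le\frac12$.

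By Cauchy's estimate, $W$ and each of its $\tau$-derivatives are $O(\tau^{-9/4})$ in $H^m_\kappa\times\R^6$. Hence \eqref{size} holds, and the derivatives of $u$ in $(\tau,y)$ of order at most $m-2$ are $O(e^{-\kappa|y|})$ pointwise.

For $\tau\ge15R$, only dyadic scales at least $R/2$ occur in $W$. Summing the differences in Lemma \ref{lem WR} over these scales, we get
\begin{equation}\label{close}
 \|u-u^R\|_{H^m_{\kappa/2}}+\|\partial_\tau(u-u^R)\|_{H^m_{\kappa/2}}+|p-p^R|+|z-z^R|\lesssim e^{-c'R},\qquad \tau\ge15R .
\end{equation}

In frame $j$, let
\[
 \eta_j=\zeta\Big(\frac{100|y|}{c\tau}\Big)\Big(1-\zeta\Big(\frac{\tau}{T_0}\Big)\Big)
\]
for $\tau\geq T_0$, and $\eta_j=0$ otherwise. For small $c$ and large $T_0$, the supports of the $\eta_j$ are disjoint, and $\tau$ is comparable to $t$ on each of them.

Let $A_j$ be the advanced potential of the current that equals $\eta_j^2J(u_j)$ in frame $j$. Define $\Theta_j$ by \eqref{phase} with $B=\sum_{k\ne j}A_k$; its additive constant is chosen below. Let $\Psi_j$ be the spinor that equals $\eta_je^{-i\Theta_j}u_j$ in frame $j$. In the original coordinates, our \textbf{approximate solution} is
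\[
 \Psi=\sum_j\Psi_j,\qquad \bA=\sum_jA_j=GJ(\Psi).
\]
The last identity holds because the supports are disjoint.

\subsection{Accuracy of approximate solutions}
The pair $(\Psi,\bA)$ solves the wave equation exactly. We now estimate its error in the Dirac equation and identify its asymptotics.

\begin{prop}\label{prop acc}
Let $\mathcal R=(i\partial_t-D-[\bA])\Psi$. There is $\delta>0$ such that, for large $t$,
\begin{equation}\label{err}
 \|\mathcal R\|_{H^{s+1}([t,t+1]\times\R^3)}\lesssim e^{-\delta t}.
\end{equation}
For suitable $d_j$, and suitable constants in the $\Theta_j$, the pair $(\Psi,\bA)$ satisfies \eqref{limit}. Moreover, $\Psi-\sum_j\psi_j^\infty$ and $\bA-\sum_jA_j^\infty$ tend to $0$ uniformly in $x$ as $t\to+\infty$, together with their derivatives in $(t,x)$ of order at most $s+1$.
\end{prop}

\begin{proof}
Since $G$ commutes with derivatives, \eqref{LW} shows that the derivatives of $A_j$ of order at most $m-2$ are $O(\jb y^{-1})$. Those of $\Psi_j$ are then $O(e^{-\kappa|y|/2})$. In particular $\mathcal R$ is bounded in $H^{m-3}([t,t+1]\times\R^3)$.

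\emph{The error.} We work in frame $j$, with $20R\le\tau\le40R$. On the support of $\eta_j$ we have $|y|\le\frac45cR$, so $\zeta_R=1$. There, $F^R(W^R)$ is the expression \eqref{F} formed with $u^R,p^R,z^R$ and with the potentials \eqref{self} and \eqref{ext} of $W^R$. We compare these with the true potentials $A_j$ and $B$.

At times $\tau'\ge15R$ in frame $k$, the current of $\Psi_k$ differs from $J(u_k^R)(\xi-z_k^R)$ by $O(e^{-c'R}e^{-\kappa|y'|/2})$. This follows from \eqref{close} and the fact that $\eta_k=1$ for $|y'|\le c\tau'/100$. By \eqref{LW}, such a difference has potential $O(e^{-c'R})$. Taking $k=j$, we see that $A_j-\cA=O(e^{-c'R})$.

Now take $k\ne j$ and a real point of $\mathcal P(\tau)$. The region $|y'|>cR$ contributes $O(e^{-c'R})$ to both \eqref{LW} and \eqref{ext}. In the region $|y'|\le cR$ we have $\hat y=y'$, and the advanced times exceed $15R$. Hence
\begin{equation}\label{BBR}
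 |B-B^R|\lesssim e^{-c'R}.
\end{equation}
Both $B$ and $B^R$ have bounded second derivatives near the support of $\eta_j$. By interpolation, \eqref{BBR} holds there for the first derivatives too. Thus $|\tilde B-\tilde B^R|\lesssim e^{-c'R}\jb y$.

With \eqref{close} and Lemma \ref{lem WR}, we conclude that $\|\eta_jF(\tau)\|_{L^2}\lesssim e^{-c'\tau}$, where $F$ is formed with the true potentials. The terms in which a derivative falls on $\eta_j$ are exponentially small as well, because $|y|\ge c\tau/100$ on their support. Returning to the original coordinates, we get $\|\mathcal R\|_{L^2([t,t+1]\times\R^3)}\lesssim e^{-c't}$. Since $m-3=s+2$, interpolation gives \eqref{err}.

\emph{The spinor.} By \eqref{Lorentz}, $p_\omega=O(\tau^{-5/4})$. So \eqref{phase}, \eqref{BB} and \eqref{BBR} give
\[
 \Theta=\omega\tau+B_0^\circ(1,0)\log\tau+\theta_0+O(\tau^{-1/4}\jb y),
\]
where $\theta_0$ is the free constant. By \eqref{size}, on the support of $\eta_j$ and in frame $j$,
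\[
 \Psi_j=e^{-i(B^\circ_0(1,0)\log\tau+\theta_0)}\,e^{-i\omega\tau}\varphi(\xi+q_v^\circ\log\tau)+O(\tau^{-1/4}e^{-\kappa|y|/2}).
\]
In the original coordinates, $e^{-i\omega\tau}\varphi(\xi+q_v^\circ\log\tau)$ becomes the spinor in \eqref{trav} evaluated at the point
\[
 (t,x)-b_j+\Lambda_j(0,q_v^\circ)\log\tau .
\]
By \eqref{Lorentz} and the computation in Section \ref{sec point}, the argument of $\varphi_j^{v_j}$ is then
\[
 x-v_jt-x_j-c_j\log(\gamma_j\tau).
\]
The total phase is $\omega_jt/\gamma_j+d_j\log\tau+\theta_0$ for a real constant $d_j$. Also $\log(\gamma_j\tau)=\log t+O(t^{-1}(\log t+|y|))$. We choose $\theta_0=d_j\log\gamma_j$. Then $\Psi_j-\psi_j^\infty\to0$ in $L^2\cap L^\infty$. The claims on its derivatives follow by interpolation.

\emph{The potential.} By \eqref{LW} and \eqref{size}, in frame $j$ we have $A_j(\tau,z+y)=V_j(y)+O(\tau^{-1})$. Hence $A_j-A_j^\infty\to0$ uniformly for bounded $|x-X_j(t)|$. Both terms are $O(\jb{x-X_j(t)}^{-1})$, because $\jb y$ and $\jb{x-X_j(t)}$ are each comparable to one plus the distance to the world line. So the convergence is uniform in $x$. By interpolation, this remains true for derivatives of order at most $s+1$.

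To obtain the $H^s$ convergence in \eqref{limit} by dominated convergence, it suffices to show that
\begin{equation}\label{far}
 |\nabla_{t,x}\partial^\alpha A_j|\lesssim\jb{x-X_j(t)}^{-2},\qquad |\alpha|\le s,\quad t\ge1.
\end{equation}
The same bound is clear for $A_j^\infty$.

We apply \eqref{LW} in frame $j$ to the differentiated current. It satisfies $|\tilde f|+\tau'|\partial_{\tau'}\tilde f|\lesssim e^{-\kappa|y'|}$. The source point lies on the future light cone of a point with $t\ge1$, so $|y'-y|\lesssim\tau'$ on the support of the integrand. The first derivatives of $\tau'$ and $Y$ with respect to $(\tau,\xi)$ are bounded, and $|\ddot z(\tau')|\lesssim\tau'^{-2}$. So the derivative of the integrand is $O(e^{-\kappa|y'|}|y'-y|^{-2})$. Integrating in $y'$ gives \eqref{far}.
\end{proof}

\section{Reduction of the problem}\label{sec reduction}

We look for the solution in the form $(\Psi+\chi,\bA+a)$. The first two equations of \eqref{MD} become
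\begin{equation}\label{nonlin}
 \cL(\chi,a)=\big([a]\chi-\mathcal R,\ J(\chi)\big),
\end{equation}
where
\begin{equation}\label{L}
 \cL(\chi,a)=\big((i\partial_t-D-[\bA])\chi-[a]\Psi,\ \ \Box a-2J(\Psi,\chi)\big).
\end{equation}
For $\nu>0$, let $\cH^n$ be the space with norm $\|e^{\nu t}f\|_{H^n(\R^{1+3})}$. Let $\cH^n_T$ be the corresponding space on $\{t>T\}$. The remaining task is the following linear statement. It imposes no condition at $t=T$.

\begin{prop}\label{prop lin}
Let $n=s+1$. There exist $\nu\in(0,\delta)$ and $C>0$ such that, for all large $T$, the operator $\cL$ has a right inverse
\[
 \mathcal S_T:\cH^n_T\times\cH^n_T\to\cH^n_T\times\cH^{n+1}_T
\]
of norm at most $C$.
\end{prop}

\begin{proof}[Proof of Theorem \ref{thm main} by Proposition \ref{prop lin}]
Since $n\ge4$, the space $\cH^n_T$ is an algebra, uniformly in $T\ge0$. By \eqref{err}, $\|\mathcal R\|_{\cH^n_T}\lesssim e^{(\nu-\delta)T}$. For large $T$, the map
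\[
 (\chi,a)\mapsto\mathcal S_T\big([a]\chi-\mathcal R,\ J(\chi)\big)
\]
is therefore a contraction of a small ball of $\cH^n_T\times\cH^{n+1}_T$. Its fixed point solves \eqref{nonlin}. Let $\psi=\Psi+\chi$ and $A=\bA+a$. The trace theorem gives
\[
 \|\chi(t)\|_{H^s}+\|a(t)\|_{H^s}+\|\nabla_{t,x}a(t)\|_{H^s}\lesssim e^{-\nu t}.
\]
Together with Proposition \ref{prop acc}, this proves \eqref{limit}.

It remains to check the gauge condition. By Sobolev embedding, $e^{\nu t}\chi$ is bounded in $C^1$ and $e^{\nu t}a$ is bounded in $C^2$. We represent $a$ by Kirchhoff's formula with data at a time $t'$ and let $t'\to+\infty$. This gives $a=G\Box a$, and hence $A=GJ(\psi)$ for $t\geq T$.

The current $J(\psi)$ and its first derivatives are $O(e^{-\nu t}+\sum_je^{-c'|x-X_j(t)|})$, so we may differentiate under the integral defining $G$. The Dirac equation implies $\partial_\mu J^\mu(\psi)=0$. Therefore $\partial_\mu A^\mu=0$.
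\end{proof}

\section{Estimates of the linearized system}\label{sec linear}

\subsection{One traveling wave}
Let $\cL_j$ be the operator \eqref{L} with $(\Psi,\bA)$ replaced by the traveling wave \eqref{trav} built from $\varphi_j$ and $v_j$.

\begin{lem}\label{lem one}
For all $\nu>0$ outside a countable set, and all integers $n\ge0$, the operator $\cL_j$ has a bounded right inverse $\cH^n\times\cH^n\to\cH^n\times\cH^{n+1}$.
\end{lem}

\begin{proof}
We omit $j$. We use the variables $t$ and $y=x-vt$, and remove the factor $e^{-i\omega t/\gamma}$ from the spinor. These operations preserve the spaces $\cH^n$, and they make the coefficients independent of $t$. We complexify as in Section \ref{sec approx} and take the Fourier--Laplace transform in $t$. This replaces $\partial_t$ by $-\lambda$, where $\re\lambda=\nu$, and gives
\[
 \cL(\lambda)(\chi,a)=\Big(-(i\lambda+H)\chi-[a]\varphi^v,\ \ \big((\lambda+v\cdot\nabla)^2-\Delta\big)a-2J(\varphi^v,\chi)\Big).
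\]
Here $H=D+iv\cdot\nabla-\omega/\gamma+[V^v]$. We regard $\cL(\lambda):H^1\times H^2\to L^2\times L^2$ as a holomorphic family on $\re\lambda>0$.

Since $|v|<1$, the operator $H$ is elliptic and self-adjoint on $H^1$. It commutes with the matrix $i$, whose eigenvalues are $\pm\sqrt{-1}$. Hence $i\lambda+H$ is invertible, and
\[
 \|(i\lambda+H)^{-1}\|_{L^2\to L^2}\le\nu^{-1}.
\]
Let $\lambda=\nu+\sqrt{-1}\,\vartheta$. At frequency $k\in\R^3$, put $\vartheta'=\vartheta+v\cdot k$. The symbol of the wave operator is
\[
 \big(\nu+\sqrt{-1}\,(\vartheta'+|k|)\big)\big(\nu+\sqrt{-1}\,(\vartheta'-|k|)\big).
\]
Since $|\vartheta'|+|k|\ge|\vartheta|$, its modulus is at least $\nu\max(|\lambda|,|k|)$. For fixed $\lambda$ it is also elliptic of order two.

So the diagonal part of $\cL(\lambda)$ is invertible. The off-diagonal entries are multiplications by decaying functions. They are compact on $H^1\times H^2$ with values in $L^2\times L^2$, and bounded on $L^2\times L^2$.

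When we eliminate $\chi$, the equation for $a$ becomes the identity plus an operator of norm at most $C\nu^{-2}|\lambda|^{-1}$ on $L^2$. Thus $\cL(\lambda)$ is invertible when $\nu^2|\lambda|$ is large. In that case
\begin{equation}\label{res}
 \|\chi\|_{L^2}+\|a\|_{H^1}+|\lambda|\|a\|_{L^2}\le C_\nu\|\cL(\lambda)(\chi,a)\|_{L^2}.
\end{equation}
By the analytic Fredholm theorem, $\cL(\lambda)$ is invertible outside a discrete, hence countable, subset of $\{\re\lambda>0\}$. Let $\nu$ differ from the real parts of its points. By continuity, \eqref{res} then holds on the whole line $\re\lambda=\nu$.

Commuting $\cL(\lambda)$ with $\nabla$ produces only multiplications by smooth functions with bounded derivatives. By elliptic regularity and induction, \eqref{res} holds with $n$ more space derivatives on both sides, uniformly on this line. We multiply by powers of $|\lambda|$, apply Plancherel's theorem and take real parts.
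\end{proof}

If we translate the traveling wave in space-time, or multiply its spinor by a constant phase, the lemma holds with the same $\nu$ and the same bound. Indeed, a translation multiplies all the norms $\cH^n$ by the same constant.

\subsection{Several traveling waves}

\begin{proof}[Proof of Proposition \ref{prop lin}]
Choose $\nu\in(0,\delta)$ so that Lemma \ref{lem one} applies to every $j$. Choose $\phi\in C_c^\infty(\R^4)$ with $\sum_{\iota\in\mathbb Z^4}\phi^2(\cdot-\iota)=1$. For $\varrho\ge1$, put $\phi_\iota=\phi(\cdot/\varrho-\iota)$. We keep only those $\iota$ for which $\operatorname{supp}\phi_\iota$ meets $\{t>T\}$, and we take $T\gg\varrho$.

Write $\varrho\iota=(t_\iota,x_\iota)$, and choose $j$ so that $|x_\iota-X_j(t_\iota)|$ is minimal. If we replace $\log t$ by $\log t_\iota$ in $(\psi_j^\infty,A_j^\infty)$, we obtain an exact traveling wave. Let $\cL_\iota$ be the linearization at this wave. It has a right inverse $\mathcal S_\iota$ that is bounded uniformly in $\iota$.

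On $\operatorname{supp}\phi_\iota$ we have $\log t-\log t_\iota=O(\varrho/T)$, and the other centers are at distance $\gtrsim T$. By Proposition \ref{prop acc}, the coefficients of $\cL-\cL_\iota$ therefore tend to $0$ in $C^n(\operatorname{supp}\phi_\iota)$ as $T\to\infty$. For fixed $\varrho$, this convergence is uniform in $\iota$. Note that $\cL-\cL_\iota$ has order zero.

Let $f\in\cH^n_T\times\cH^n_T$. Extend it linearly to $\bar f\in\cH^n\times\cH^n$, with a bound independent of $T$, and set
\[
 \mathcal Sf=\sum_\iota\phi_\iota\,\mathcal S_\iota(\phi_\iota\bar f).
\]
The supports of the $\phi_\iota$ have bounded overlap. So, uniformly in $\varrho\geq1$,
\[
 \sum_\iota\|\phi_\iota g\|_{\cH^n}^2\lesssim\|g\|^2_{\cH^n},\qquad
 \Big\|\sum_\iota g_\iota\Big\|_{\cH^n}^2\lesssim\sum_\iota\|g_\iota\|_{\cH^n}^2
 \quad\text{if }\operatorname{supp}g_\iota\subset\operatorname{supp}\phi_\iota ,
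\]
and likewise for $\cH^{n+1}$. Hence $\mathcal S$ is bounded into $\cH^n_T\times\cH_T^{n+1}$, uniformly in $\varrho$ and $T$. On $\{t>T\}$ we have
\[
 \cL\mathcal Sf=f+\sum_\iota\big((\cL\phi_\iota-\phi_\iota\cL)+\phi_\iota(\cL-\cL_\iota)\big)\mathcal S_\iota(\phi_\iota\bar f).
\]
The commutator is
\[
 (\cL\phi_\iota-\phi_\iota\cL)(\chi,a)=\big(i\alpha^\mu(\partial_\mu\phi_\iota)\chi,\ \ 2\partial^\mu\phi_\iota\,\partial_\mu a+(\Box\phi_\iota)a\big).
\]
It has norm $O(\varrho^{-1})$ from $\cH^n\times\cH^{n+1}$ to $\cH^n\times\cH^n$. Therefore $\|\cL\mathcal S-I\|\le C\varrho^{-1}+o(1)$ as $T\to\infty$. We fix $\varrho$ and then take $T$ large, so that this norm is at most $\frac12$. Then $\mathcal S_T=\mathcal S(\cL\mathcal S)^{-1}$ has the required properties.
\end{proof}

This completes the proof of Theorem \ref{thm main}.

\section{The small amplitude case}\label{sec small}

Let $U$ be the positive radial ground state of the Choquard equation
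\[
 -\tfrac12\Delta U+\tfrac12U-\cN(U^2)U=0.
\]
Define
\[
 L_-=-\tfrac12\Delta+\tfrac12-\cN(U^2),\qquad L_+=L_--2U\cN(U\,\cdot\,).
\]
Since $U>0$, the kernel of $L_-$ is spanned by $U$. By Lenzmann \cite{Lenzmann}, the kernel of $L_+$ is spanned by $\partial_1U,\partial_2U,\partial_3U$. Scaling gives $L_+(2U+y\cdot\nabla U)=-U$. We use the following existence result.

\begin{thm*}[Comech--Stuart {\cite[Theorem 1.1]{CS}}]
There is $\omega_*>-1$ such that, for $\omega\in(-1,\omega_*)$, equation \eqref{stat} has a solution
\[
 \varphi_\omega(x)=\big(\varepsilon^3f_\varepsilon(\varepsilon x),\ \varepsilon^2g_\varepsilon(\varepsilon x)\big)\in\CC^2\times\CC^2,\qquad \varepsilon=\sqrt{1-\omega^2}.
\]
The map $\varepsilon\mapsto(f_\varepsilon,g_\varepsilon)\in H^2$ is $C^\infty$. As $\varepsilon\to0$, it converges in $H^2$ to $(\frac i2\sigma\cdot\nabla(U\mathbf n),\,U\mathbf n)$, where $\mathbf n\in\CC^2$ is a unit vector.
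\end{thm*}

Nondegeneracy is preserved by rotations and constant phases. So Corollary \ref{cor small} follows from Theorem \ref{thm main} and the next proposition.

\begin{prop}
For small $\varepsilon$, the wave $\varphi_\omega$ is nondegenerate, and $M<0$.
\end{prop}

\begin{proof}
Condition (i) of Definition \ref{def nd} is part of the theorem above. For $w(x)=(\varepsilon w_1(\varepsilon x),w_2(\varepsilon x))$, write
\[
 Lw=\big(\varepsilon h_1(\varepsilon x),\ \varepsilon^2h_2(\varepsilon x)\big),\qquad L_\varepsilon(w_1,w_2):=(h_1,h_2).
\]
The operator $L_\varepsilon$ is symmetric. We have $\omega+1=\frac12\varepsilon^2+O(\varepsilon^4)$ and
\[
 V^0=\varepsilon^2\,\cN\big(|g_\varepsilon|^2+\varepsilon^2|f_\varepsilon|^2\big)(\varepsilon x),\qquad
 V^l=2\varepsilon^3\,\cN\big(\re f_\varepsilon^*\sigma_lg_\varepsilon\big)(\varepsilon x).
\]
Hardy's inequality gives $\|\cN(fg)\|_{L^\infty}\lesssim\|f\|_{H^1}\|g\|_{L^2}$. It follows that $L_\varepsilon\to L_0$ in the norm of operators $H^1\to L^2$, where
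\[
 L_0\begin{pmatrix}w_1\\w_2\end{pmatrix}
 =P_0\begin{pmatrix}w_1\\w_2\end{pmatrix}-\begin{pmatrix}0\\ \cN(U^2)w_2+2\cN(U\re\mathbf n^*w_2)\,U\mathbf n\end{pmatrix},
 \qquad P_0=\begin{pmatrix}-2&i\sigma\cdot\nabla\\ i\sigma\cdot\nabla&\frac12\end{pmatrix}.
\]
The operator $P_0:H^1\to L^2$ is invertible and $L_0-P_0$ is compact, so $L_0$ is Fredholm.

\emph{Mass and spin.} We have
\[
 \varepsilon^{-1}M=\varepsilon^2\|f_\varepsilon\|_{L^2}^2-\|g_\varepsilon\|_{L^2}^2\to-\|U\|_{L^2}^2 .
\]
After rescaling, \eqref{stat} says that $(f_\varepsilon,g_\varepsilon)$ is annihilated by $P_0$ plus a matrix potential. This potential converges uniformly to one that vanishes at infinity. By Lemma \ref{lem decay}, $\jb y(f_\varepsilon,g_\varepsilon)$ is bounded in $L^2$. Since $y\times\nabla U=0$, the orbital part of $\varepsilon^{-1}S$ tends to $0$. Hence
\[
 \varepsilon^{-1}S\to\tfrac12\|U\|_{L^2}^2\,\mathbf n^*\sigma\mathbf n\ne0 .
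\]

\emph{The kernel.} If $L_0(w_1,w_2)=(0,h)$, then $w_1=\frac i2\sigma\cdot\nabla w_2$. The equation for $w_2$ then splits. The operator acts as $L_+$ on the real component $\re\mathbf n^*w_2$, and as $L_-$ on the three remaining real components. Thus $\dim\ker L_0=3+3=6$.

For small $\varepsilon$, the operators $L_\varepsilon$ are uniformly bounded below on $H^1\cap(\ker L_0)^\perp$. So $\dim\ker L_\varepsilon\le6$. Since $M\ne0$ and $S\ne0$, Lemma \ref{lem M} gives the opposite inequality. This proves (ii). It also shows that $\ker L_\varepsilon$ is a complement of $H^1\cap(\ker L_0)^\perp$ in $H^1$.

\emph{The charge.} Differentiating \eqref{stat} gives $L\partial_\omega\varphi_\omega=-\varphi_\omega$. Let $w^\varepsilon=(w_1^\varepsilon,w_2^\varepsilon)$ be the rescaling of $\partial_\omega\varphi_\omega$ as above. Then
\[
 L_\varepsilon w^\varepsilon=-(\varepsilon^2f_\varepsilon,\ g_\varepsilon),\qquad
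 \varepsilon Q'=2\re\int\big(\varepsilon^2f_\varepsilon^*w_1^\varepsilon+g_\varepsilon^*w_2^\varepsilon\big).
\]
By symmetry, both identities persist if we add an element of $\ker L_\varepsilon$ to $w^\varepsilon$. So we may assume $w^\varepsilon\perp\ker L_0$. Then $w^\varepsilon$ converges in $H^1$ to a solution of $L_0w=-(0,U\mathbf n)$. Modulo $\ker L_0$, this solution has $w_2=(2U+y\cdot\nabla U)\mathbf n$. Therefore
\[
 \varepsilon Q'\to2\int U(2U+y\cdot\nabla U)=\|U\|_{L^2}^2>0,
\]
and (iii) holds for small $\varepsilon$.
\end{proof}

\end{document}
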